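# A counterexample to Huckleberry's conjecture on proper ℝ-actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huckleberry conjectured that if $\mathbb R$ acts properly by automorphisms on a contractible bounded domain of holomorphy $D\subset\mathbb C^n$, then $D/\mathbb Z$ is Stein. This is known for $n\le2$. We disprove it for every $n\ge3$, with a hyperconvex domain on which all $\mathbb R$-invariant holomorphic functions are constant. We also prove that one consequence of the conjecture does hold: the universal globalization of any $\mathbb R$-action on any bounded domain of holomorphy is Stein.

## 1. Introduction

The following conjecture of A. Huckleberry is stated by Miebach and Oeljeklaus [MO].

> **Conjecture.** Let $D\subset\mathbb C^n$ be a contractible bounded domain of holomorphy with a proper action of $\mathbb R$ by holomorphic automorphisms. Then $D/\mathbb Z$ is Stein.

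It would provide a Stein quotient of $D$ by $\mathbb R$, as in the theory of compact group actions.

A related question concerns the *universal globalization* of a complex manifold $X$ with an $\mathbb R$-action $(\phi_t)$. This is a complex manifold $X^*$ containing $X$ as an open set, on which the action extends to a holomorphic $\mathbb C$-action, such that $\{\tau\in\mathbb C:\phi_\tau x\in X\}$ is nonempty and connected for every $x\in X^*$ (see [HI], [CIT], [MO, §2.1]). It exists and is Hausdorff if $X$ is a bounded domain of holomorphy [IST]. Whether $X^*$ is Stein when $X$ is Stein is recorded as an open problem in [IT].

**Previous results.** The conjecture was proved for the ball by de Fabritiis and Iannuzzi [FI], for bounded homogeneous domains by Miebach [Mi], and for all simply connected bounded domains of holomorphy in $\mathbb C^2$ by Miebach and Oeljeklaus [MO]. There are related positive results for crown domains [V] and for unipotent groups acting on products of future tubes [Ku]. The non-Stein quotients given in [MO] come from manifolds that are not simply connected. The globalization $X^*$ is known to be Stein when $X/\mathbb Z$ is Stein [CIT, MO], and for taut Stein surfaces with a proper action [IT].

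**New results.** Write psh for plurisubharmonic. A domain is *hyperconvex* if it has a negative psh function tending to $0$ at the boundary.

**Theorem A.** *For every $n\ge3$ there is a bounded hyperconvex domain of holomorphy $D\subset\mathbb C^n$, homeomorphic to $\mathbb R^{2n}$, with a proper $\mathbb R$-action by automorphisms, such that:*

1. *$D/\mathbb Z$ is not Stein;*
2. *every $\mathbb R$-invariant holomorphic function on $D$ is constant;*
3. *$D^*$ is biholomorphic to $\mathbb C^n$, and is a principal $\mathbb C$-bundle over a manifold without nonconstant continuous psh functions.*

Thus the conjecture holds exactly when $n\le2$. Part 3 also gives a free proper holomorphic $\mathbb C$-action on $\mathbb C^3$ with no nonconstant invariant holomorphic function. By contrast, every free algebraic $\mathbb C$-action on $\mathbb C^3$ is conjugate to a translation [Ka].

**Theorem B.** *For every $\mathbb R$-action by automorphisms on a bounded domain of holomorphy $D\subset\mathbb C^n$, the universal globalization $D^*$ is Stein.*

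**Method.** We work in the setting of Lárusson and Shafikov [LS]. They study domains that meet every orbit of a real holomorphic flow in an interval or a half-line, called *interval domains* and *half-spaces*. Their key step, which Lemma 2 below loosely resembles, is to carry a neighbourhood of a troublesome point into the domain by a biholomorphism that slides along the orbits.

A domain $D$ as above is an interval domain in $D^*$ for the imaginary-time flow. To prove Theorem A we build a half-space over a bad orbit space, one piece at a time. At each step we slide the enlarged half-space back into the previous one, using a complex time that depends holomorphically on the point. In the limit this gives a bounded realization. The orbit space is an increasing union of the kind constructed by Fornæss [F], Wold [W2], and Boc Thaler and Forstnerič [BF]. To prove Theorem B we continue functions from $D$ along the imaginary-time orbits.

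## 2. Preliminaries

Fix $m=n-1\ge2$. Points of $\mathbb C^m$ are written $q$, or $(z,w)\in\mathbb C\times\mathbb C^{m-1}$. Put
$$B_r=\{|q|<r\},\qquad Z=\mathbb C^*\times\mathbb C^{m-1},\qquad \mathbb H=\{\eta\in\mathbb C:\operatorname{Re}\eta>0\}.$$
Let $\mathcal P$ be the set of continuous real-valued psh functions on $\mathbb C^m$.

We use two published theorems.

* **Wold** [W1, Theorem 1]. There is an injective holomorphic map $\theta:\mathbb C^m\to Z$ whose image is Runge in $Z$ but not in $\mathbb C^m$. This is stated for $m=2$; for larger $m$, take the product with $\mathbb C^{m-2}$.
* **Andersén–Lempert** [AL]. An injective holomorphic map $\mathbb C^m\to\mathbb C^m$ with Runge image is a locally uniform limit of automorphisms.

We also use two standard facts.

* **(B)** A continuous map that is within $c$ of the identity on a closed ball of radius $c$ has the centre of that ball in its image. This follows from Brouwer's theorem.
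* **(H)** A locally uniform limit of injective holomorphic maps from a connected $n$-manifold to $\mathbb C^n$ is injective, unless its Jacobian vanishes identically.

Call $\iota:\mathbb C^m\to Z$ *admissible* if it is injective and holomorphic and its image is Runge in $Z$. We then write
$$\iota=(e^\lambda,\mu),$$
with $\lambda:\mathbb C^m\to\mathbb C$ and $\mu:\mathbb C^m\to\mathbb C^{m-1}$ holomorphic.

**Lemma 1.**

*(a) If $\iota$ is admissible, $K\subset\mathbb C^m$ is compact and $\varepsilon>0$, then there is $\alpha\in\operatorname{Aut}\mathbb C^m$ with $|\alpha(\lambda(q),\mu(q))-q|<\varepsilon$ on $K$.*

*(b) For any nonempty open sets $U,V\subset\mathbb C^m$ there is an admissible $\iota$ such that $\inf_V u\circ\iota\le\sup_U u\circ\iota$ for all $u\in\mathcal P$.*

*Proof.* (a) The map $\tilde\iota=(\lambda,\mu)$ is injective. The map $(s,w)\mapsto(e^s,w)$ takes its image biholomorphically onto $\iota(\mathbb C^m)$. Hence every holomorphic function on $\tilde\iota(\mathbb C^m)$ is a limit of entire functions $f(e^s,w)$ with $f\in\mathcal O(Z)$. By Andersén–Lempert, $\tilde\iota$ is a limit of automorphisms $\alpha_\nu$. Applying (B) to $\tilde\iota^{-1}\circ\alpha_\nu$ shows that $\alpha_\nu^{-1}\circ\tilde\iota\to\mathrm{id}$ uniformly on $K$.

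(b) Since $\theta(\mathbb C^m)$ is not Runge in $\mathbb C^m$, the Oka–Weil theorem gives $r>0$ such that the polynomial hull $H$ of $\theta(\overline B_r)$ is not contained in $\theta(\mathbb C^m)$. The hull of a connected compact set is connected. Therefore $H$ meets $\theta(\partial B_R)$ for every $R>r$.

Choose a closed ball in $U$, with centre $p$ and radius $\delta$, and a point $v\in V$ outside it. For a unitary map $g$, set $\iota(q)=\theta\big(\tfrac r\delta\, g(q-p)\big)$. This map is admissible and sends the chosen ball onto $\theta(\overline B_r)$. For a suitable $g$ we have $\iota(v)\in H$. The claim follows because polynomial and psh hulls coincide. ∎

## 3. Enlarging a half-space and sliding it back

For $r>0$ and $a\in\mathcal P$, put
$$X(r,a)=\{(q,\zeta)\in B_r\times\mathbb C:\operatorname{Re}\zeta>a(q)\}.$$
Let $\phi_\tau(q,\zeta)=(q,\zeta+i\tau)$. The domain $X(r,a)$ is invariant in real time. In $B_r\times\mathbb C$ it is a half-space for the imaginary-time flow.

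**Lemma 2 (sliding).** *Let $X=X(r,a)$, with $a\ge1$ on $\overline B_r$. Let $L\subset X$ be compact and $\varepsilon>0$. There are an injective holomorphic map $F:\mathbb C^m\times\mathbb H\to\mathbb C^n$ and constants $\gamma,A>0$ such that $|F-\mathrm{id}|<\varepsilon$ on $L$, and $F(x)\in X$ for every $x=(q,\eta)\in\mathbb C^m\times\mathbb H$ satisfying*
$$\operatorname{dist}(x,X)<\gamma\qquad\text{or}\qquad|\eta|\ge A(1+|q|).\tag{1}$$

*Proof.* For $\kappa,\delta>0$ set
$$F(q,\eta)=\Big(\frac q{1+\delta\eta},\ \eta+\kappa\sqrt\eta\Big),$$
with the principal square root. The derivative of the last component has positive real part on the convex set $\mathbb H$. So that component is injective in $\eta$, and $F$ is injective. Note that $\operatorname{Re}\sqrt\eta\ge\sqrt{|\eta|/2}$ on $\mathbb H$.

Fix $\kappa$ with $\kappa|\sqrt\eta|<\varepsilon/2$ on $L$. Then fix $A_0$ with $\kappa\sqrt{A_0/2}>\max_{\overline B_r}a$. If $|\eta|\ge A_0$, then $F(q,\eta)\in X$ as soon as $q/(1+\delta\eta)\in B_r$.

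For $\delta=0$, the map $F$ sends the compact set $\overline X\cap\{|\eta|\le A_0\}$ into the open set $\{(q,\zeta)\in\mathbb C^n:\operatorname{Re}\zeta>a(q)\}$. Fix $\delta>0$ so small that this remains true and $|F-\mathrm{id}|<\varepsilon$ on $L$. Since $|1+\delta\eta|>1$, we obtain $F(\overline X)\subset X$.

Put $A=\max\{A_0,1/(\delta r)\}$. If $|\eta|\ge A(1+|q|)$, then $|q/(1+\delta\eta)|\le|q|/(\delta|\eta|)<r$, so $F(q,\eta)\in X$.

It follows that the set of $x$ with $\operatorname{dist}(x,X)\le1/2$ and $F(x)\notin X$ is bounded. It is also closed and disjoint from $\overline X$, so it has positive distance from $\overline X$. This gives $\gamma$. ∎

The next proposition is the main step. Although $\iota$ need not have Runge image in $\mathbb C^m$, a strongly sheared lift of $\iota$ has approximate left inverses.

**Proposition 3.** *Let $X=X(r,a)$, let $\iota=(e^\lambda,\mu)$ be admissible, and suppose $\iota(\overline B_r)\subset B_{r'}$. Let $L\subset X$ and $L^*\subset\mathbb C^n$ be compact, and let $\varepsilon>0$. Then there are $M>0$ and $a'\in\mathcal P$ such that, with*
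$$I(q,\zeta)=(\iota(q),\ \zeta+M\lambda(q)),\qquad X'=X(r',a'),$$
*the following hold.*

*(i) $a'\circ\iota=a+M\operatorname{Re}\lambda$ on $\overline B_r$. Thus $I(X)$ is the part of $X'$ over $\iota(B_r)$.*

*(ii) There is an injective holomorphic map $\Psi:X'\to X$ with $|\Psi\circ I-\mathrm{id}|<\varepsilon$ on $L$.*

*(iii) There is $G\in\operatorname{Aut}\mathbb C^n$ with $|G\circ I-\mathrm{id}|<\varepsilon$ on $L^*$.*

*Proof.* Translations in $\zeta$ commute with $I$, so we may assume $a\ge1$ on $\overline B_{r+1}$. Apply Lemma 2, with $\varepsilon/2$, to a compact neighbourhood $L^+$ of $L$ in $X$. This gives $F,\gamma,A$. Decrease $\gamma$ so that $\gamma<\min\{1,\varepsilon/2\}$ and $L^+$ contains the $\gamma$-neighbourhood of $L$.

For (ii) it suffices to construct an injective holomorphic map $E:X'\to\mathbb C^m\times\mathbb H$ whose values all satisfy (1), with $|E\circ I-\mathrm{id}|<\gamma$ on $L$. We then take $\Psi=F\circ E$.

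All choices in Steps 1–3 are independent of $M$.

**Step 1: bounded coordinates.** Choose $r_1\in(r,r+1)$ and put $K=\overline B_{r_1}$. If $r_1$ is close enough to $r$, then $\iota(K)\subset B_{r'}$ and, by uniform continuity of $a$,
$$q\in K,\quad\operatorname{Re}\eta\ge a(q)-\gamma/3\quad\Longrightarrow\quad\operatorname{dist}((q,\eta),X)<\gamma/2.\tag{2}$$
Choose $C>0$ with $\operatorname{Re}\lambda>-C$ on $K$, and let
$$\Sigma=\{(s,w):\operatorname{Re}s>-C,\ |w|<r'\}.$$
Put $\sigma(s,w)=\alpha\big(s/(1+cs),w\big)$, with $\alpha$ from Lemma 1(a) and $0<c<1/C$. This map is holomorphic, injective and bounded on $\Sigma$. Choosing first $\alpha$ and then a small $c$, we arrange that
$$|\sigma(\lambda(q),\mu(q))-q|<\gamma/8\qquad(q\in K).\tag{3}$$
Set $T=A(1+\sup_\Sigma|\sigma|)$.

**Step 2: separating the branches of the logarithm.** Consider the entire function
$$\beta(\xi)=1-\int_0^1e^{-\xi x}\,dx.$$
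It satisfies $\beta(0)=0$ and $\beta(2\pi ik)=1$ for integers $k\ne0$. Both $\beta$ and $\beta'$ are bounded on every right half-plane, and $|\beta'|\le1$ on $\{\operatorname{Re}\xi\ge-1\}$.

The image of $\iota$ is Runge in $Z$, and polynomials in $z,1/z,w$ are dense in $\mathcal O(Z)$. So there is a polynomial $P$ with
$$|P(e^\lambda,e^{-\lambda},\mu)-\lambda|<\min\{1,\gamma/(8T)\}\quad\text{on }K.$$
On the convex domain $W=\{(z,w,s):|z|<r',\ (s,w)\in\Sigma\}$, define
$$h(z,w,s)=T\,\beta\big(s-P(z^2e^{-s},e^{-s},w)\big).$$
The arguments of $P$ are bounded on $W$, so the argument of $\beta$ stays in a right half-plane. Moreover, $z$ enters only through $z^2e^{-s}$. Hence there is a constant $C_1$ such that
$$|h|\le C_1,\qquad|\partial_sh|\le C_1,\qquad|\partial_zh|\le C_1|e^{-s}|\qquad\text{on }W.\tag{4}$$
If $z=e^{\lambda(q)}$ and $s=\lambda(q)+2\pi ik$, then $z^2e^{-s}=e^{\lambda(q)}$. The choice of $P$ therefore gives
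$$\big|h(\iota(q),\lambda(q)+2\pi ik)-T\beta(2\pi ik)\big|<\gamma/8\qquad(q\in K,\ k\in\mathbb Z).\tag{5}$$
Put $T_1=T+C_1$.

**Step 3: extending $a$ to $Z$.** By the Runge property, $\iota(\overline B_r)$ is $\mathcal O(Z)$-convex. Hence there are polynomials $g_1,\dots,g_l$ in $z,1/z,w$ with
$$\max_i|g_i|<1\ \text{ on }\iota(\overline B_r),\qquad\max_i|g_i|>2\ \text{ on }Z\setminus\iota(B_{r_1}).$$
Indeed, small multiples of $z$, $1/z$ and the coordinates of $w$ handle all points outside a compact subset of $Z$. Holomorphic convexity and compactness handle the remaining points.

Let $\rho=\log\max\{1,|g_1|,\dots,|g_l|\}$, and choose $N$ with $N\log2>\max\{T_1+1,\max_Ka\}$. Define
$$b=\max\{a\circ\iota^{-1},N\rho\}\ \text{ on }\iota(K),\qquad b=N\rho\ \text{ on }Z\setminus\iota(K).$$
Near $\iota(\partial K)$ we have $b=N\rho$, so $b$ is continuous and psh on $Z$. It satisfies
$$b\circ\iota=a\ \text{ on }\overline B_r,\qquad b\circ\iota\ge a\ \text{ on }K,\qquad b>T_1+1\ \text{ off }\iota(K).\tag{6}$$
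We put $b=+\infty$ on $\{z=0\}$.

**Step 4: definition of $a'$ and $E$.** Set
$$a'=\max\{b+M\log|z|,\,-CM\}\ \text{ on }Z,\qquad a'=-CM\ \text{ on }\{z=0\}.$$
Let $d$ bound the orders of the poles of the $g_i$. As $z\to0$ we have $b\le Nd\log(1/|z|)+O(1)$, locally uniformly in $w$. For $M>Nd$ it follows that $a'=-CM$ near $\{z=0\}$, so $a'\in\mathcal P$. Property (i) follows from (6) and the choice of $C$.

For $(z,w,\zeta')\in X'$ write
$$s=\zeta'/M,\qquad t=ze^{-s}.$$
The inequality $\operatorname{Re}\zeta'>a'(z,w)$ gives
$$(z,w,s)\in W,\qquad|t|\le e^{-b(z,w)/M}<1.\tag{7}$$
Define
$$E(z,w,\zeta')=(\sigma(s,w),\eta),\qquad\eta=M(1-t)+h(z,w,s).$$

This map is injective if $M>C_1$. Indeed, $\sigma(s,w)$ determines $(s,w)$. For fixed $(s,w)$, (4) gives
$$|\eta(z_1)-\eta(z_2)|\ge(M-C_1)\,|e^{-s}|\,|z_1-z_2|.$$

**Step 5: the image of $E$.** We show that, for large $M$, every value of $E$ lies in $\mathbb C^m\times\mathbb H$ and satisfies (1). By the choice of $T$, this holds whenever $\operatorname{Re}\eta\ge T$. By (4), it therefore holds whenever $M(1-\operatorname{Re}t)\ge T_1$.

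It remains to treat the points of $X'$ where
$$M(1-\operatorname{Re}t)<T_1.\tag{8}$$
Below, $o(1)$ denotes a quantity tending to $0$ as $M\to\infty$, uniformly over these points.

By (7), $M(1-\operatorname{Re}t)\ge M(1-e^{-b/M})$. For large $M$ we have $M(1-e^{-(T_1+1)/M})>T_1$. Thus (6) and (8) force $(z,w)=\iota(q)$ with $q\in K$, and then
$$M(1-\operatorname{Re}t)\ge M(1-e^{-a(q)/M})=a(q)+o(1).$$
Since $|t|<1$, we also have
$$|1-t|^2\le2(1-\operatorname{Re}t)<2T_1/M.$$
But $t=e^{\lambda(q)-s}$. Hence $s=\lambda(q)+2\pi ik+o(1)$ for some integer $k$.

By (5) and the bound on $\partial_sh$ in (4), both of which are uniform in $k$,
$$|h(z,w,s)-T\beta(2\pi ik)|\le\gamma/8+o(1).$$
So for large $M$,
$$\operatorname{Re}\eta\ge a(q)+T\beta(2\pi ik)-\gamma/3.$$

If $k\ne0$, this gives $\operatorname{Re}\eta\ge T$, because $a(q)\ge1>\gamma$.

If $k=0$, it gives $\operatorname{Re}\eta\ge a(q)-\gamma/3>0$. In this case (3) yields $|\sigma(s,w)-q|\le\gamma/8+o(1)<\gamma/2$. By (2), the point $E(z,w,\zeta')$ is at distance less than $\gamma$ from $X$.

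**Step 6: approximation.** At the point $I(q,\zeta)$ we have
$$s=\lambda(q)+\zeta/M,\qquad M(1-t)=M(1-e^{-\zeta/M}).$$
As $M\to\infty$, these tend to $\lambda(q)$ and $\zeta$, uniformly on compact sets. Hence, uniformly on $L$,
$$E\circ I(q,\zeta)\longrightarrow\big(\sigma(\lambda(q),\mu(q)),\ \zeta+h(\iota(q),\lambda(q))\big).$$
By (3) and (5), the limit is within $\gamma/4$ of $(q,\zeta)$. This proves (ii) for all large $M$.

For (iii), take $\alpha^*$ from Lemma 1(a) for the projection of $L^*$ to $\mathbb C^m$, with error $\varepsilon/2$. The map
$$G(z,w,\zeta')=\big(\alpha^*(\zeta'/M,w),\ M(1-ze^{-\zeta'/M})\big)$$
is an automorphism of $\mathbb C^n$. The same limits give (iii) for all large $M$. ∎

## 4. Proof of Theorem A

Every $X(r,a)$ carries a continuous negative psh function $u$ such that $\{u\le-\varepsilon\}$ is compact for all $\varepsilon>0$. One such function is
$$u=\max\Big\{|q|-r,\ \ a(q)-\operatorname{Re}\zeta,\ \ -\operatorname{Re}\frac1{\zeta+c}\Big\},\qquad c>-\min_{\overline B_r}a.\tag{9}$$

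### The induction

Let $Q_1,Q_2,\dots$ be copies of $\mathbb C^m$, and let $Y_j=Q_j\times\mathbb C$. Distances between maps into $Y_j$ are measured in the coordinates of $Y_j$.

Consider all triples $(i,U,V)$ in which $U,V\subset Q_i$ are open balls with rational centres and radii. List them, with repetitions allowed, as $(i_j,U_j,V_j)$, $j\ge1$, so that $i_j\le j$.

We construct:

* admissible maps $\iota_j:Q_j\to Q_{j+1}$, with lifts $I_j:Y_j\to Y_{j+1}$ as in Proposition 3;
* half-spaces $X_j=X(r_j,a_j)\subset Y_j$;
* injective holomorphic maps $\Psi_j:X_{j+1}\to X_j$ and biholomorphisms $G_j:Y_{j+1}\to Y_j$.

Once $\iota_j$ and $I_j$ are chosen, we regard them as inclusions. Write
$$\Phi_{i,j}=\Psi_i\circ\dots\circ\Psi_{j-1}:X_j\to X_i,\qquad\Gamma_j=G_1\circ\dots\circ G_{j-1}:Y_j\to Y_1,$$
where an empty composition is the identity.

Start with $X_1=X(1,0)=B_1\times\mathbb H$, a closed ball $L_0\subset X_1$, and $L_0^*=\varnothing$. Given $X_j$, make the following choices in order.

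1. Choose $\iota_j$ by Lemma 1(b), applied to $U_j$ and $V_j$ viewed as open subsets of $Q_j$.

2. Choose $r_{j+1}$ so that $B_{r_{j+1}}\subset Q_{j+1}$ contains $\iota_j(\overline B_{r_j})$ and the images of the closed balls of radius $j$ about $0$ in $Q_1,\dots,Q_j$.

3. Let $u_j$ be a positive multiple of the function (9) on $X_j$, with $u_j<-1$ on $L_0$. Choose a compact set $L_j\subset X_j$ whose interior contains $L_{j-1}$ and the sets $\{u_i\le-1/j\}\subset X_i$ for all $i\le j$.

4. Using (B), choose $c_j>0$ so that every continuous $f:L_j\to Y_j$ with $|f-\mathrm{id}|\le c_j$ satisfies
$$f(L_j)\supset\{u_j\le-1/j\},\qquad f(L_0)\subset\{u_j<-1\}.\tag{10}$$

5. Choose a compact set $L_j^*\subset Y_j$ containing $L_{j-1}^*$, the closed balls of radius $j$ about $0$ in $Y_1,\dots,Y_j$, and the set $\{|\Gamma_j|\le j+1\}$.

6. Apply Proposition 3 to $X_j,\iota_j,r_{j+1},L_j,L_j^*$. This gives $I_j,X_{j+1},\Psi_j,G_j$. By uniform continuity near the compact sets, we can take $\varepsilon$ so small that
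$$|\Phi_{i,j+1}-\Phi_{i,j}|<2^{-j}c_i\ \text{ on }L_j\quad(i\le j),\qquad|\Gamma_{j+1}-\Gamma_j|<2^{-j}\ \text{ on }L_j^*.\tag{11}$$

Let $Q=\bigcup Q_j$, $Y=\bigcup Y_j$ and $X=\bigcup X_j$ be the direct limits. They are connected, Hausdorff, second countable complex manifolds. Every compact subset of $X$ lies in some $L_j$, and every compact subset of $Y$ lies in some $L_j^*$.

The maps $I_j$ commute with $\phi_\tau$. So $Y\to Q$ is a holomorphic principal $\mathbb C$-bundle, trivial over each $Q_j$. In particular $\mathbb C$ acts freely and properly on $Y$. By choice 2 and Proposition 3(i), $X$ meets every fibre in an $\mathbb R$-invariant half-plane. Hence $\mathbb R$ acts properly on $X$, and $X^*=Y$.

Each $X_j$ is homeomorphic to $\mathbb R^{2n}$. An increasing union of open cells is an open cell [Br], so $X$ is homeomorphic to $\mathbb R^{2n}$.

### $X$ is a bounded hyperconvex domain

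By (11), for each $i$ the maps $\Phi_{i,j}$ converge locally uniformly to a holomorphic map $\Phi_i:X\to Y_i$. It takes values in the closure of $X_i$, and $|\Phi_i-\mathrm{id}|\le c_i$ on $L_i$.

By (10), the image of $\Phi_i$ contains $L_0$, so its Jacobian does not vanish identically. By (H), applied on each $X_j$, the map $\Phi_i$ is injective and hence open. Since $X_i$ is the interior of its closure in $Y_i$, we get $\Phi_i(X)\subset X_i$.

In particular $\Phi_1$ embeds $X$ in $B_1\times\mathbb H$. Composing with a Cayley transform in the last variable identifies $X$ with a bounded domain $D\subset\mathbb C^n$.

The functions $v_i=u_i\circ\Phi_i$ are negative and psh on $X$. By (10) and the injectivity of $\Phi_i$,
$$v_i<-1\ \text{ on }L_0,\qquad v_i>-1/i\ \text{ on }X\setminus L_i.$$
Let $v$ be the upper semicontinuous regularization of $\sup_iv_i$. It is psh, $v\le0$, and $v\le-1$ in the interior of $L_0$. By the maximum principle $v<0$. Also $v>-1/i$ off $L_i$, so $D$ is hyperconvex. The function $-\log(-v)$ is a psh exhaustion, so $D$ is a domain of holomorphy.

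### The three assertions

*Part 3.* By (11), the maps $\Gamma_j$ converge to a holomorphic map $\Gamma:Y\to\mathbb C^n$. Moreover $|\Gamma\circ\Gamma_j^{-1}-\mathrm{id}|\le1$ on the closed ball of radius $j+1$. By (B), $\Gamma(Y)$ contains the ball of radius $j$ for every $j$. So $\Gamma$ is surjective, and it is injective by (H). Thus $D^*\cong\mathbb C^n$.

Let $u$ be a continuous psh function on $Q$. Its restriction to $Q_{j+1}$ belongs to $\mathcal P$, so choice 1 gives $\inf_{V_j}u\le\sup_{U_j}u$. Any two points $p,p'\in Q$ lie in a common $Q_i$. Letting rational balls in $Q_i$ shrink to $p$ and to $p'$ gives $u(p')\le u(p)$. Hence $u$ is constant. In particular $\mathcal O(Q)=\mathbb C$.

*Part 2.* An $\mathbb R$-invariant holomorphic function on $X$ is constant on each fibre of the surjective submersion $X\to Q$, because the fibres are half-planes. It therefore descends to $Q$ and is constant.

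*Part 1.* Suppose that $X/\mathbb Z$ is Stein. Two distinct fibres of $X/\mathbb Z\to Q$ are disjoint closed complex submanifolds. By Cartan's Theorem B, there is $f\in\mathcal O(X/\mathbb Z)$ equal to $0$ on one and to $1$ on the other. Then $\int_0^1f\circ\phi_t\,dt$ defines a nonconstant $\mathbb R$-invariant holomorphic function on $X$. This contradicts part 2. ∎

## 5. Proof of Theorem B

The notation in this section is independent of §§2–4. We use three published results.

* **Mok–Yau** [MY]. A bounded domain of holomorphy has a unique complete Kähler–Einstein metric of Ricci curvature $-1$. The density of its volume form with respect to Lebesgue measure tends to $+\infty$ at the boundary.
* **Kiselman's minimum principle** [Ki]. Let $\Omega\subset\mathbb C_\tau\times\mathbb C^n_x$ be pseudoconvex and invariant under real translations in $\tau$, with connected fibres over $x$. If $\Theta$ is psh on $\Omega$ and independent of $\operatorname{Re}\tau$, then $\inf_\tau\Theta(\tau,x)$ is psh on the projection of $\Omega$.
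* **Narasimhan** [N]. A complex manifold with a continuous strictly psh exhaustion is Stein.

The use of logarithms of Jacobians below is inspired by Siu's work on the Serre problem [S].

**Step 1: continuation along the orbits.** The map $\mathbb C\times D\to D^*$, $(\tau,y)\mapsto\phi_\tau y$, is a surjective submersion. Its fibres are connected horizontal strips in the variable $\tau$, possibly of infinite width. So a holomorphic function on $\mathbb C\times D$ descends to $D^*$ if it is invariant under
$$(\tau,y)\mapsto(\tau-s,\phi_sy),\qquad s\in\mathbb R.\tag{12}$$

Let $g(t)=\pi^{-1/2}e^{-t^2}$. Since $D$ is bounded, the maps
$$f_k(\tau,y)=\int_{\mathbb R}k\,g(k(t-\tau))\,\phi_t(y)\,dt,\qquad k=1,2,\dots,$$
are holomorphic. They are invariant under (12), so they define maps $f_k:D^*\to\mathbb C^n$. On $D$ these converge locally uniformly to the identity.

Consequently, near each point of $D^*$ some $f_k\circ\phi_\tau$ is an immersion. Summing the squared norms of countably many such maps, with small positive weights, gives a smooth strictly psh function $\psi\ge0$ on $D^*$. It remains to find a continuous psh exhaustion.

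**Step 2: growth of the Jacobians.** Let $\ell_t=\log\det\phi_t'$ be the branch that is continuous on $\mathbb R\times D$ and has $\ell_0=0$. Then
$$\ell_{t+s}(y)=\ell_t(\phi_sy)+\ell_s(y).\tag{13}$$
Fix $y_0\in D$ and a compact set $K\subset D$ containing $\phi_{[-1,1]}(y_0)$. By Cauchy's estimates, $\operatorname{Re}\ell_t$ is bounded above, uniformly in $t$, on a relatively compact connected neighbourhood of $K$. The Borel–Carathéodory inequality, applied along finitely many chains of balls, gives
$$\sup_K|\ell_t|\le C(1+|\ell_t(y_0)|)$$
with $C$ independent of $t$. Together with (13), this yields
$$1+|\ell_{t+s}(y_0)|\le C'(1+|\ell_t(y_0)|)\qquad(|s|\le1).$$
So $\sup_K|\ell_t|$ grows at most exponentially in $|t|$. Therefore
$$\Lambda(\tau,y)=2\int_{\mathbb R}g(t-\tau)\,\ell_t(y)\,dt$$
is holomorphic on $\mathbb C\times D$. Since $\int g(t-\tau)\,dt=1$ for all complex $\tau$, (13) gives
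$$\Lambda(\tau-s,\phi_sy)=\Lambda(\tau,y)-2\ell_s(y)\qquad(s\in\mathbb R).\tag{14}$$
By Step 1, the formula
$$H(\sigma,\phi_\tau y)=\Lambda(\tau,y)-\Lambda(\tau-\sigma,y)$$
defines a holomorphic function $H$ on $\mathbb C\times D^*$. The integral formula shows that $|H(is,x)|=O(e^{2s^2})$ for real $s$, locally uniformly in $x$. Hence
$$v(x)=\sup_{s\in\mathbb R}\big(\operatorname{Re}H(is,x)-e^{3s^2}\big)$$
is locally a supremum over a compact interval. It is thus continuous and psh on $D^*$.

**Step 3: the exhaustion.** Let $u$ be the logarithm of the Kähler–Einstein volume density, plus a constant chosen so that $u\ge0$. It is a smooth psh exhaustion of $D$. Invariance of the metric gives $u\circ\phi_t=u-2\operatorname{Re}\ell_t$. Put
$$u_0(y)=u(y)-\operatorname{Re}\Lambda(0,y)=\int_{\mathbb R}g(t)\,u(\phi_ty)\,dt.$$
This is a continuous nonnegative exhaustion of $D$, since a bound on $u_0(y)$ bounds $u(\phi_ty)$ for some $|t|\le1$.

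The manifold $\Omega=\{(\tau,x)\in\mathbb C\times D^*:\phi_{-\tau}x\in D\}$ is biholomorphic to $\mathbb C\times D$, so it is Stein. Writing $y=\phi_{-\tau}x$ and $s=\operatorname{Im}\tau$, define on $\Omega$
$$\Theta(\tau,x)=u(y)-\operatorname{Re}\Lambda(\tau,y)+v(x)+e^{3s^2}+s^2.$$
This function is continuous and psh. By (14) it is independent of $\operatorname{Re}\tau$. Since $\Lambda(\tau,y)=\Lambda(0,y)+H(\tau,x)$, the definition of $v$ gives
$$\Theta(is,x)\ge u_0(\phi_{-is}x)+s^2.$$
Hence the sets $\{(s,x):(is,x)\in\Omega,\ \Theta(is,x)\le c\}$ are compact.

Let $U(x)=\inf_\tau\Theta(\tau,x)$. Kiselman's principle, applied over coordinate balls in $D^*$, shows that $U$ is psh. Its sublevel sets $\{U\le c\}$ are the projections of the compact sets above. So $U$ is also lower semicontinuous, and it is an exhaustion. Thus $U+\psi$ is a continuous strictly psh exhaustion, and $D^*$ is Stein. ∎

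**Remark.** Theorem B does not extend to all Stein manifolds, as one can see from a theorem of Zaffran. Let $E$ be the quotient of $\mathbb C\times(\mathbb C^*)^2$ by
$$(\omega,z_1,z_2)\mapsto(\omega+1,z_1^2z_2,z_1z_2),$$
with $\mathbb C$ acting by translation in $\omega$. Each $E_h=\{|\operatorname{Im}\omega|<h\}$ is a flat bundle over an annulus, and $E_h^*=E$. By the main theorem of [Z], $E_h$ is Stein for small $h$ and is not Stein for large $h$. If $E$ were Stein, every $E_h$ would be Stein. So for small $h$, the Stein manifold $E_h$ has a non-Stein globalization.

## References

[AL] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).

[BF] L. Boc Thaler, F. Forstnerič, *A long $\mathbb C^2$ without holomorphic functions*, Anal. PDE 9 (2016); arXiv:1511.05075.

[Br] M. Brown, *The monotone union of open $n$-cells is an open $n$-cell*, Proc. Amer. Math. Soc. 12 (1961).

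[CIT] E. Casadio Tarabusi, A. Iannuzzi, S. Trapani, *Globalizations, fiber bundles and envelopes of holomorphy*, Math. Z. 233 (2000).

[F] J. E. Fornæss, *An increasing sequence of Stein manifolds whose limit is not Stein*, Math. Ann. 223 (1976).

[FI] C. de Fabritiis, A. Iannuzzi, *Quotients of the unit ball of $\mathbb C^n$ for a free action of $\mathbb Z$*, J. Anal. Math. 85 (2001).

[HI] P. Heinzner, A. Iannuzzi, *Integration of local actions on holomorphic fiber spaces*, Nagoya Math. J. 146 (1997).

[IST] A. Iannuzzi, A. Spiro, S. Trapani, *Complexification of holomorphic actions and the Bergman metric*, Internat. J. Math. 15 (2004).

[IT] A. Iannuzzi, S. Trapani, *A classification of taut, Stein surfaces with a proper $\mathbb R$-action*, Math. Ann. 352 (2012); arXiv:1004.2862.

[Ka] S. Kaliman, *Free $\mathbb C_+$-actions on $\mathbb C^3$ are translations*, Invent. Math. 156 (2004).

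[Ki] C. O. Kiselman, *The partial Legendre transformation for plurisubharmonic functions*, Invent. Math. 49 (1978).

[Ku] M. Kukol, *Extended future tube conjecture for unipotent subgroups*, arXiv:2609.10214.

[LS] F. Lárusson, R. Shafikov, *Schlicht envelopes of holomorphy and foliations by lines*, J. Geom. Anal. 19 (2009).

[Mi] C. Miebach, *Quotients of bounded homogeneous domains by cyclic groups*, Osaka J. Math. 47 (2010); arXiv:0803.4476.

[MO] C. Miebach, K. Oeljeklaus, *On proper $\mathbb R$-actions on hyperbolic Stein surfaces*, Doc. Math. 14 (2009); arXiv:0906.3395.

[MY] N. Mok, S.-T. Yau, *Completeness of the Kähler–Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions*, Proc. Sympos. Pure Math. 39, Part 1 (1983).

[N] R. Narasimhan, *The Levi problem for complex spaces II*, Math. Ann. 146 (1962).

[S] Y.-T. Siu, *Holomorphic fiber bundles whose fibers are bounded Stein domains with zero first Betti number*, Math. Ann. 219 (1976).

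[V] S. Vitali, *Quotients of the crown domain by a proper action of a cyclic group*, arXiv:1208.1304.

[W1] E. F. Wold, *A Fatou–Bieberbach domain in $\mathbb C^2$ which is not Runge*, Math. Ann. 340 (2008); arXiv:math/0702195.

[W2] E. F. Wold, *A long $\mathbb C^2$ which is not Stein*, Ark. Mat. 48 (2010).

[Z] D. Zaffran, *Holomorphic functions on bundles over annuli*, Math. Ann. 341 (2008).
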